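\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\pf}{\noindent{\bf Proof.}\ }
\def\qed{\hfill ~\vrule height6pt width6pt depth0pt\medskip}
\newcommand{\huaJ}{\mathcal{J}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dM}{\mathrm{d}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Img}{\mathrm{Im}}

\begin{document}
\title{Generalized complex structures, holomorphic curves\\ and symplectic rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first prove Gromov compactness for holomorphic curves in the symplectic locus of a closed generalized complex manifold. There is no restriction on the dimension, on the twisting $3$-form, or on the singularities and multiplicities of the type change locus. We then define genus zero Gromov--Witten invariants in the semipositive case and apply them to generalized complex fillings of contact manifolds. In particular, type change cannot be created inside a Darboux ball, and generalized complex structures violate the relative $h$-principle in every even dimension greater than two.
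\end{abstract}

\section{Introduction}

Courant algebroids arose in the work of Liu, Weinstein and Xu \cite{LWX} on doubles of Lie bialgebroids. Hitchin \cite{Hitchin} and Gualtieri \cite{Gualtieri} discovered that complex structures on exact Courant algebroids interpolate between symplectic and complex geometry. Their notion has since been carried over to generalized contact bundles \cite{VW} and, by Lang, Sheng and Wade \cite{LSW}, to the $\mathsf E$-Courant algebroids of \cite{CLS}. In the exact case the local structure was determined by Bailey \cite{Bailey}. The global picture is much less clear. Cavalcanti and Gualtieri \cite{CGsurgery,CGblowup} used type change to build generalized complex manifolds that are neither complex nor symplectic. It is therefore a basic question whether type change makes the theory flexible, or whether the rigidity of symplectic topology survives.

\medskip

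The main source of that rigidity is Gromov's theory of holomorphic curves \cite{Gromov}. A closed generalized complex manifold $M$ is symplectic on an open set $W$, whose complement $D$ is the \emph{type change locus} when $W\neq\emptyset$. The symplectic form has poles along $D$, and one has to prevent curves from running into them. For \emph{stable} structures, where $D$ is cut out transversally, there is a normal form near $D$ \cite{CGstable} which gives $W$ cylindrical ends. In dimension four, Cavalcanti and Wensink \cite{CW} have recently related stable structures to symplectic ones, and have found almost complex manifolds with no stable structure. In general, however, $D$ may be singular and non-reduced. Its germs are as complicated as the degeneracy divisors of arbitrary holomorphic Poisson structures, and no normal form is available.

\medskip

This paper has two goals. The first is to show that holomorphic curve theory works on $W$ without any assumption on $D$. The second is to deduce global rigidity theorems, which to our knowledge are the first of their kind for generalized complex structures with arbitrary type change in dimensions above four. We prove the following.

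\begin{itemize}
\item[$\bullet$] There are a proper function $\tau:W\to[0,\infty)$, a tame almost complex structure on $W$ and a constant $C$ such that every closed connected holomorphic curve $u$ satisfies
$$\max\tau\circ u-\min\tau\circ u\leq C\Big(1+\int u^*\omega\Big).$$
A similar estimate holds for curves with boundary. Hence Gromov compactness holds in $W$ (Theorem \ref{thm:main} and Corollary \ref{cor:compact}).

\item[$\bullet$] If $W$ is semipositive, it has genus zero Gromov--Witten invariants. If $D\neq\emptyset$, all those with a point constraint and at least one further compact constraint vanish (Theorems \ref{thm:GW} and \ref{thm:vanishing}).

\item[$\bullet$] Let $X$ be a generalized complex filling of a contact manifold $Y$. Assume that $\dim X\leq 6$ or that $c_1(X)$ vanishes on $\pi_2(X)$. Then $Y$ is not overtwisted, and if $Y$ is the standard sphere, then $X$ has no type change (Theorem \ref{thm:filling}). Consequently, in every even dimension greater than two, some symplectic germ along the boundary of a ball extends to a generalized almost complex structure on the ball, but to no generalized complex structure (Corollary \ref{cor:noh}).

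\item[$\bullet$] If $\dim M=4$ and $W$ contains a symplectic sphere of nonnegative square, then $D=\emptyset$. So McDuff's classification of rational and ruled surfaces holds for generalized complex manifolds (Theorem \ref{thm:four}).
\end{itemize}

The idea is to work one complex dimension higher, somewhat as one homogenizes a contact structure. The canonical bundle of $M$, with its zero section removed, is a generalized complex manifold $P$ with a cocompact action of $\C^*$. It contains $W$ as a \emph{closed} symplectic leaf. An invariant generalized metric on $P$ makes this leaf holomorphic, and turns symplectic area into a bound for Riemannian area in $P$. Thus the bounded geometry of $P$ controls the curves, however degenerate the geometry of $W$ may be.

The ingredients have separate histories. The structure on $P$ goes back to Polishchuk \cite{Polishchuk} for holomorphic Poisson manifolds; for the generalized complex version, see \cite{CGstable}. The linear algebra of generalized metrics is due to Gualtieri \cite{Gualtieri}, and the taming property is familiar from generalized K\"ahler structures of symplectic type \cite{EFG}. The monotonicity argument is classical \cite{Gromov,Sikorav}, and the curve counts in our applications follow McDuff \cite{McDuff90,McDuff91}. What is new is their combination into an estimate that needs no information about $D$.

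\medskip

Section 2 fixes conventions. Section 3 contains the compactness theorem, and Section 4 the Gromov--Witten invariants. We treat fillings in Section 5 and four-manifolds in Section 6.

\section{Preliminaries}

All manifolds are smooth. Unless stated otherwise, $M$ is connected of dimension $2n\geq4$, and $H$ is a closed $3$-form on $M$. We refer to \cite{Gualtieri} for the facts recalled here without proof.

\subsection{Generalized complex structures and pure spinors}

We equip $\TT M=TM\oplus T^*M$ with the $H$-twisted Dorfman bracket and the pairing $\langle X+\xi,Y+\eta\rangle=\frac12(\xi(Y)+\eta(X))$.

\begin{defi}{\rm(\cite{Gualtieri,Hitchin})}
A \emph{generalized almost complex structure} is an orthogonal endomorphism $\huaJ$ of $\TT M$ with $\huaJ^2=-1$. It is a \emph{generalized complex structure} if its $i$-eigenbundle $L$ is involutive.
\end{defi}

In the terminology of \cite{LSW}, this is the case of an exact Courant algebroid, with pairing in the trivial line bundle.

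The bundle $\TT M$ acts on forms by $(X+\xi)\cdot\rho=i_X\rho+\xi\wedge\rho$. The forms annihilated by $L$ make up the \emph{canonical line bundle} $K\subset\wedge^\bullet T^*M\otimes\C$. Conversely, a line bundle of forms whose annihilator $L$ has rank $2n$ and satisfies $L\cap\overline L=0$ determines a generalized almost complex structure. With $\dM_H=\dM+H\wedge$, integrability means that every local frame $\rho$ of $K$ satisfies
\begin{equation}\label{eq:int}
\dM_H\rho=e\cdot\rho\qquad\mbox{for a local section }e\mbox{ of }\overline L.
\end{equation}
For a real $2$-form $b$, replacing $(K,H)$ by $(e^{-b}\wedge K,H+\dM b)$ gives another generalized complex structure, called a \emph{$B$-field transform}.

The map $Q=\mathrm{pr}_{TM}\circ\huaJ|_{T^*M}$ is a Poisson bivector, unchanged by $B$-field transforms. The symplectic form on its leaves is
\begin{equation}\label{eq:leaf}
\omega(Q\xi,w)=-\xi(w),\qquad \xi\in T^*M,\quad w\in\Img\, Q.
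\end{equation}

\begin{defi}
The \emph{symplectic locus} of $\huaJ$ is the open set $W$ on which $Q$ is invertible. We put $D=M\setminus W$.
\end{defi}

Equivalently, $W$ is the set where the degree zero component $\rho_0$ of a frame of $K$ is nonzero. Over $W$ there is a unique frame with $\rho_0=1$. It has the form $e^{B+i\omega}$, where $B$ is real and $\omega$ is the form \eqref{eq:leaf}, and it satisfies
\begin{equation}\label{eq:closed}
\dM_He^{B+i\omega}=0.
\end{equation}
Thus $\dM\omega=0$ and $H=-\dM B$ on $W$. Near a compact subset of $W$, a $B$-field transform reduces $\huaJ$ to the ordinary symplectic structure $\omega$, with $H=0$. So symplectic cutting and pasting can be carried out inside $W$.

By Bailey's theorem \cite{Bailey}, $\huaJ$ is locally a $B$-field transform of the product of a symplectic structure and a holomorphic Poisson structure. Hence $D$ is locally the product of a ball with the zero set of a holomorphic function. It follows that $W$ is connected and dense as soon as it is nonempty.

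\subsection{Generalized metrics and symplectic leaves}

A \emph{generalized metric} compatible with $\huaJ$ is a $\huaJ$-invariant positive definite subbundle $C_+\subset\TT M$ of rank $2n$. Such subbundles are the sections of a bundle with contractible fibre $U(n,n)/(U(n)\times U(n))$, so they exist and any two are homotopic. There are a Riemannian metric $g$ and a $2$-form $b$ such that $C_+$ and $C_-=C_+^\perp$ are the graphs of $b\pm g:TM\to T^*M$. The restrictions of $\huaJ$ to $C_\pm\cong TM$ are $g$-orthogonal almost complex structures $J_\pm$. We write $c_1(M)=c_1(TM,J_+)$.

\begin{lem}\label{lem:tame}
At every point, $\Img\, Q$ is invariant under $J_+$, and
$$\omega(w,J_+w)=g(w,w),\qquad\forall~w\in\Img\, Q.$$
\end{lem}

\pf For $v\in TM$ we have $gv=\frac12(v+bv+gv)-\frac12(v+bv-gv)$. Hence $Q(gv)=Av$, where $A=\frac12(J_+-J_-)$. Since $J_+A=-AJ_-$, the image of $A$ is $J_+$-invariant. For $w=Av$, \eqref{eq:leaf} gives
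$$\omega(w,J_+w)=-g(v,J_+Av)=g(J_+v,Av)=\tfrac12\big(|v|^2-g(J_+v,J_-v)\big)=|Av|^2.$$
\qed

In particular, $c_1(M)$ restricts to the first Chern class of $(W,\omega)$.

\section{Canonical bundles and holomorphic curves}

In this section $M$ is closed and $W\neq\emptyset$. Let $P$ be the complement of the zero section in $K$. It is a principal $\C^*$-bundle $\pi:P\to M$. Every point $p\in P$ is a form on $M$ at $\pi(p)$, so $P$ carries the tautological form $\varrho$ given by $\varrho_p=\pi^*p$. We write $H$ also for $\pi^*H$.

\begin{pro}\label{pro:P}
The form $\Psi=\dM_H\varrho$ defines a $\C^*$-invariant generalized complex structure on $(P,H)$. The section $e^{B+i\omega}:W\to P$ identifies $(W,\omega)$ with one of its symplectic leaves.
\end{pro}

\pf Let $\rho$ be a frame of $K$ over an open set $U$, and let $\zeta$ be the corresponding fibre coordinate. Then $P|_U=U\times\C^*$ and $\varrho=\zeta\rho$. By \eqref{eq:int},
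$$\Psi=\zeta\, y\cdot\rho,\qquad y=\frac{\dM\zeta}{\zeta}+e.$$
The form $\Psi$ has no zeros, since $i_{\zeta\partial_\zeta}\Psi=\varrho$.

Let $V$ be the complexified vertical tangent bundle. On $P|_U$, the form $\rho$ is annihilated by $L\oplus V$. As $e\in\overline L$, the element $y$ is isotropic. By the Clifford relation, $\Psi$ is annihilated by
$$L_P=\C y\oplus\{x\in L\oplus V~|~\langle x,y\rangle=0\}.$$
This bundle has rank $2n+2$, because $\langle\zeta\partial_\zeta,y\rangle\neq0$. So it is the full annihilator of $\Psi$.

Suppose that $cy+\ell+v\in L_P\cap\overline{L_P}$, with $c\in\C$, $\ell\in L$ and $v\in V$. Its component in $T^*\C^*\otimes\C$ is a multiple of both $\dM\zeta$ and $\dM\overline\zeta$, so both multiples vanish. It follows that $c=0$ and $\ell\in L\cap\overline L=0$. The orthogonality conditions now read $\dM\zeta(v)=\dM\overline\zeta(v)=0$, whence $v=0$. Thus $\Psi$ defines a generalized almost complex structure. It is integrable because $\dM_H\Psi=0$. It is invariant because the action of $\lambda\in\C^*$ multiplies $\Psi$ by $\lambda$.

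Over $W$, take $\rho=e^{B+i\omega}$. By \eqref{eq:closed}, $\Psi=\dM\zeta\wedge e^{B+i\omega}$. This is a $B$-field transform of the product of $(W,\omega)$ with the complex manifold $\C^*$. Its symplectic leaves are the level sets of $\zeta$, each with the form $\omega$. \qed

From now on we regard $W$ as the leaf $\{\zeta=1\}$ of $P$.

\begin{ex}{\rm
For a holomorphic Poisson structure on a complex surface, $K$ has a local frame $\rho=f+\dM z\wedge\dM w$ with $f$ holomorphic, and $D=\{f=0\}$. Here
$$\Psi=\dM(\zeta f)+\dM\zeta\wedge\dM z\wedge\dM w.$$
This corresponds to the Jacobian Poisson structure with Casimir function $\zeta f$, and $W$ is the hypersurface $\zeta f=1$. It is closed in $P$ whatever the singularities of $f$ are.
}\end{ex}

Choose a Riemannian metric on $M$, use it to measure forms, and define
$$\tau:P\longrightarrow\R,\qquad\tau(p)=\log\|p\|.$$
The form $\dM\tau$ is $\C^*$-invariant. On $W$ we have $\tau=\log(\|\rho\|/|\rho_0|)$ for any local frame $\rho$. So $\tau|_W$ is nonnegative and proper, and it tends to $+\infty$ along $D$.

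The quotient $\TT P/\C^*$ is a vector bundle over $M$. Therefore $P$ has $\C^*$-invariant compatible generalized metrics, and any two are homotopic through such. Fix one. Let $g$ be the resulting Riemannian metric on $P$, and denote the almost complex structure $J_+$ of $P$ by $I$. Both are $\C^*$-invariant. By Lemma \ref{lem:tame}, $W$ is an almost complex submanifold of $(P,I)$, and
\begin{equation}\label{eq:key}
\omega(v,Iv)=|v|^2,\qquad\forall~v\in TW.
\end{equation}
All norms below are taken with respect to $g$. We do not claim that $\omega$ is bounded, or that the metric induced on $W$ has bounded curvature.

\begin{defi}
Let $a\geq0$. An $\omega$-tame almost complex structure $J$ on $W$ is \emph{$a$-admissible} if
$$\omega(v,Jv)>\tfrac12|v|^2\qquad\mbox{and}\qquad|Jv-Iv|<\tfrac18|v|$$
for all nonzero tangent vectors $v$ to $W$ at points where $\tau\geq a$. It is \emph{standard at infinity} if it equals $I$ outside a compact set.
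\end{defi}

By \eqref{eq:key}, $I$ is $0$-admissible, and a structure that is standard at infinity is $a$-admissible for large $a$. The property of being $a$-admissible, with $a$ fixed, is preserved by sufficiently $C^0$-small perturbations supported in any given compact set.

Since $\C^*$ acts cocompactly on $(P,g,I)$, we can fix $r>0$, smaller than the injectivity radius, with the following property. For $x\in P$, use normal coordinates on the closed ball $B(x,r)$. Let $\beta_x$ be the $2$-form with constant coefficients that equals $g(I\cdot,\cdot)$ at $x$. Then on $B(x,r)$ Euclidean lengths are at most twice $g$-lengths, and
\begin{equation}\label{eq:beta}
|\beta_x(v,w)|\leq2|v||w|,\qquad\beta_x(v,Iv)\geq\tfrac34|v|^2.
\end{equation}

\begin{lem}\label{lem:mono}
Let $J$ be $a$-admissible, and let $u:\Sigma\to W$ be a nonconstant $J$-holomorphic map from a compact connected Riemann surface. Suppose that $x\in u(\Sigma)$ and that $B(x,r)$ lies in $\{\tau\geq a\}$ and misses $u(\partial\Sigma)$. Then
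$$\int_{u^{-1}B(x,r)}u^*\omega\geq\frac{r^2}{256}.$$
\end{lem}

\pf For $v\in TW$ over $B(x,r)$, admissibility and \eqref{eq:beta} give
$$|Jv|\leq2|v|,\qquad\beta_x(v,Jv)\geq\tfrac12|v|^2,\qquad\omega(v,Jv)\geq\tfrac12|v|^2.$$
So on $u^{-1}B(x,r)$, the $g$-area element of $u$ is bounded above by both $4u^*\beta_x$ and $4u^*\omega$.

For $0<t\leq r$, let $\alpha(t)>0$ be the $g$-area of $u$ on $u^{-1}B(x,t)$. For almost every $t$, the boundary of this set is a finite union of closed curves. Let $\ell(t)$ be the total $g$-length of their images. The coarea formula gives $\alpha'(t)\geq\ell(t)$ almost everywhere. The integral of a primitive of $\beta_x$ over a closed curve in the ball is at most the square of its Euclidean length. By Stokes' theorem,
$$\alpha(t)\leq4\int_{u^{-1}B(x,t)}u^*\beta_x\leq16\,\ell(t)^2\leq16\,\alpha'(t)^2.$$
Hence the increasing function $\sqrt\alpha$ has derivative at least $1/8$ almost everywhere, and $\alpha(r)\geq r^2/64$. The symplectic area is at least $\alpha(r)/4$. \qed

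\begin{thm}\label{thm:main}
Let $(M,H,\huaJ)$ be a closed generalized complex manifold with nonempty symplectic locus $(W,\omega)$. There is a constant $C$ with the following property. Let $a\geq0$, let $J$ be $a$-admissible, and let $u:\Sigma\to W$ be a $J$-holomorphic map from a compact connected Riemann surface, possibly with nodes and boundary. Then for every $z_0\in\Sigma$,
\begin{equation}\label{eq:main}
\max_\Sigma\,\tau\circ u~\leq~\max\Big\{a,\max_{\partial\Sigma\cup\{z_0\}}\tau\circ u\Big\}+C\Big(1+\int_\Sigma u^*\omega\Big).
\end{equation}
One constant $C$ serves for any compact family of invariant generalized metrics on $P$.
\end{thm}

\pf As $\dM\tau$ is invariant, there is a constant $\Lambda$ with $|\dM\tau|<\Lambda$ on $P$. Let $m$ be the first term on the right of \eqref{eq:main}, and put $E=\int u^*\omega$.

Suppose that $\max\tau\circ u\geq m+2N\Lambda r$ for an integer $N\geq1$. Since $\Sigma$ is connected, there are points $x_1,\dots,x_N\in u(\Sigma)$ with $\tau(x_j)=m+2j\Lambda r$. Each of them lies on a nonconstant component of $u$. On $B(x_j,r)$ we have $|\tau-\tau(x_j)|<\Lambda r$. So these balls are pairwise disjoint and lie in $\{\tau>m\}$. In particular they lie in $\{\tau\geq a\}$ and miss $u(\partial\Sigma)$. Lemma \ref{lem:mono} and the tameness of $J$ give $Nr^2/256\leq E$. Therefore
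$$\max\tau\circ u\leq m+2\Lambda r\big(1+256E/r^2\big).$$
This proves \eqref{eq:main}. The constants $r$ and $\Lambda$ can be chosen uniformly in compact families. \qed

\begin{cor}\label{cor:compact}
Fix $a$, $E$ and a compact set $Z\subset W$. There is a compact subset of $W$ that contains every connected compact holomorphic curve, for every $a$-admissible structure, which has area at most $E$, meets $Z$, and has its boundary, if any, in $Z$. Consequently, Gromov's compactness theorem holds in $W$ for closed curves meeting a given compact set, and for curves with boundary on a compact Lagrangian submanifold.
\end{cor}

\pf The first assertion follows from \eqref{eq:main}, since $\tau|_W$ is proper and nonnegative. Gromov's theorem applies to sequences of curves that stay in a compact set. \qed

\begin{rmk}{\rm
The proof of Theorem \ref{thm:main} only uses the part of $u$ in $\{\tau>m\}$. So it also gives the $C^0$-estimate for Floer's equation with a compactly supported Hamiltonian, with energy in place of area. The theorem applies, for example, to the open leaf of any generically symplectic compact holomorphic Poisson manifold, with the imaginary part of its holomorphic symplectic form.
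}\end{rmk}

\section{Gromov--Witten invariants of generalized complex manifolds}

We keep the notation of Section 3. Recall that $(W,\omega)$ is \emph{semipositive} if there is no spherical class $A$ with $\omega(A)>0$ and $3-n\leq c_1(A)<0$. This is automatic for $n\leq3$.

Let $k\geq1$. Let $A\in H_2(W;\Z)$ be a nonzero class which is not of the form $mA'$ with $m\geq2$, $A'$ spherical and $c_1(A')=0$. Let $a_1,\dots,a_k\in H_*(W;\Z)$ be classes whose codimensions add up to
$$d=2n+2c_1(A)+2k-6.$$
We represent them by pseudocycles \cite[Section 6.5]{MS}, which have relatively compact images.

\begin{thm}\label{thm:GW}
Assume that $W$ is semipositive. Let $J$ be standard at infinity. After a small generic perturbation of the pseudocycles, and of $J$ in a sufficiently large compact set, there are finitely many simple $J$-holomorphic spheres of class $A$ with $k$ marked points on the given pseudocycles. Their signed number
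$$N_A(a_1,\dots,a_k)\in\Z$$
depends only on $\huaJ$, $A$ and the classes $a_i$.
\end{thm}

\pf For closed manifolds this is the construction of \cite[Theorem 6.6.1]{MS}. It has two analytic inputs, compactness and transversality. We verify both, taking care that the perturbations needed for the second do not spoil the first.

Choose $a\leq a'$ such that $J=I$ on $\{\tau\geq a\}$ and the pseudocycles lie in a compact subset of $\{\tau<a'\}$. We may assume $E=\omega(A)>0$. Put $a''=a'+C(1+E)+1$. We only allow perturbations of $J$ that are supported in the compact set $\{\tau\leq a''\}$ and are small enough to remain $a$-admissible. For all of them, Theorem \ref{thm:main} shows that every stable map of area at most $E$ which meets the closure of one of the pseudocycles lies in $\{\tau\leq a''-1\}$. So Gromov compactness holds for these maps.

Transversality for simple stable maps of genus zero \cite[Theorem 6.2.6]{MS} is obtained by perturbing $J$ near their images. It therefore holds, for a generic allowed perturbation, for all simple stable maps in $\{\tau<a''\}$.

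Now the usual dimension count applies. By transversality and semipositivity, all holomorphic spheres in $\{\tau<a''\}$ have $c_1\geq0$. Consider a limit of the curves being counted which is not itself a simple sphere. Its underlying simple stable map has the same image and the same values at the marked points. It either has a node, or has Chern number less than $c_1(A)$, by the hypothesis on $A$. So it belongs to a family of dimension at most $d-2$, and generic pseudocycles avoid these families. Hence the count is finite.

Finally, take two sets of choices. Join the invariant generalized metrics by a path, with associated structures $I_t$. Since tame structures form a bundle with contractible fibres, the two almost complex structures are joined by a tame path $J_t$ with $J_t=I_t$ outside a fixed compact set. Join the pseudocycles by bordisms, which again have relatively compact images. The constant in Theorem \ref{thm:main} is uniform in $t$, so the preceding argument applies to the whole family. The families of dimension at most $d-2$ are still avoided in the presence of one parameter. The parametrized moduli space is thus a compact oriented one-dimensional cobordism between the two counts. \qed

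\begin{rmk}\label{rmk:one}{\rm
Suppose that all the constraints are points, and that $J$ is standard at infinity but not necessarily generic. Assume that exactly one stable $J$-holomorphic map of class $A$ satisfies the constraints, and that it is an embedded sphere which is regular for the constrained problem. By Corollary \ref{cor:compact} and the implicit function theorem, this remains true after the small perturbations above. Hence $N_A=\pm1$.
}\end{rmk}

\begin{thm}\label{thm:vanishing}
Assume that $W$ is semipositive and $D\neq\emptyset$. Then
$$N_A(\pt,a_2,\dots,a_k)=0,\qquad\forall~k\geq2.$$
\end{thm}

\pf Represent $a_2$ by a pseudocycle in a compact subset of $\{\tau<a\}$. Since $W$ is dense and $D\neq\emptyset$, the function $\tau|_W$ is unbounded. Since $W$ is connected, we may represent $\pt$ by a point $q$ with $\tau(q)>a+C(1+\omega(A))$. Compute the invariant with a small perturbation of $I$, which is $0$-admissible. By \eqref{eq:main}, no curve of class $A$ meets both the pseudocycle and $q$. \qed

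\section{Generalized complex fillings of contact manifolds}

\begin{defi}
A \emph{generalized complex filling} of a closed connected contact manifold $(Y,\xi)$ is a compact connected generalized complex manifold $X$ with $\partial X=Y$ and the following property. The boundary lies in the symplectic locus, and near it $\omega$ has an outward pointing Liouville vector field that induces $\xi$. The twisting $3$-form on $X$ is arbitrary.
\end{defi}

When $D=\emptyset$, this is a strong symplectic filling. In general, after a $B$-field transform, we can attach to $X$ any symplectic manifold with concave boundary $(Y,\xi)$, scaling it and inserting a piece of the symplectization if necessary.

We use the following published results. Overtwistedness is understood in the sense of \cite{BEM}.

\begin{itemize}
\item[\rm(R1)] An overtwisted contact manifold has no semipositive strong symplectic filling \cite{Gromov,Eliashberg,Niederkruger,BEM}.
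\item[\rm(R2)] There is a Stein cobordism from any overtwisted contact $3$-manifold to $(S^3,\xi_\std)$ \cite{EH}.
\item[\rm(R3)] Let $V$ be a connected almost complex cobordism of dimension $2n\geq6$ between nonempty contact manifolds, compatible with their contact structures. If the negative boundary is overtwisted, then $V$ has a Liouville cobordism structure between them in the given homotopy class \cite{EM}.
\item[\rm(R4)] A strong symplectic filling of $(S^{2n-1},\xi_\std)$ whose symplectic form vanishes on $\pi_2$ is diffeomorphic to a ball (Gromov and Eliashberg--Floer--McDuff \cite{Gromov,McDuff91}).
\end{itemize}

\begin{lem}\label{lem:cob}
Let $X$ be a generalized complex filling of an overtwisted $(Y,\xi)$, with $n\geq3$. There are a Liouville cobordism $V$ from $(Y,\xi)$ to $(S^{2n-1},\xi_\std)$ and a map $f:X\cup V\to X$ such that $c_1(X\cup V)=f^*c_1(X)$.
\end{lem}

\pf Let $\widehat X=\partial(X\times[0,1])$ be the double of $X$, with folding map $f:\widehat X\to X$. Then $T\widehat X\oplus\R^2\cong f^*TX\oplus\C$ has a complex structure $j$, which equals $J_+\oplus i$ on the first copy of $X$. Let $V$ be the second copy of $X$ with an open ball removed. On the new boundary sphere, $j$ extends over the removed ball. Since $TS^{2n}$ is stably trivial, we can deform $j$ there to $J_\std\oplus i$, where $J_\std$ is the structure along the boundary of the unit ball in $\C^n$.

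Take $j$ orthogonal, and let $e_1,e_2$ be the basis of $\R^2$. Then $je_1$ is a section of the unit $S^{2n}$-bundle of $TV\oplus\R e_2$, equal to $e_2$ over $\partial V$. If it is homotopic to $e_2$ relative to $\partial V$, then $j$ is homotopic relative to $\partial V$ to a structure $J\oplus i$. The only obstruction is an integer in $H^{2n}(V,\partial V;\Z)$. Connected sum with a stably framed closed manifold $N$ changes this integer by $\chi(N)/2-1$, up to an overall sign, because the Gauss map of $N$ has degree $\chi(N)/2$. Using copies of $S^1\times S^{2n-1}$ or of $S^2\times S^{2n-2}$, we make the obstruction zero.

Extend $f$ by collapsing the added summands. We obtain an almost complex structure on $V$, compatible with both contact structures, which together with $J_+$ has first Chern class $f^*c_1(X)$. Now apply (R3). \qed

\begin{thm}\label{thm:filling}
Let $X$ be a $2n$-dimensional generalized complex filling of $(Y,\xi)$, with $n\geq2$. Assume that $n\leq3$, or that $c_1(X)$ vanishes on $\pi_2(X)$.
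\begin{itemize}
\item[\rm(i)] If $(Y,\xi)=(S^{2n-1},\xi_\std)$, then the symplectic locus is all of $X$.
\item[\rm(ii)] The contact structure $\xi$ is not overtwisted.
\end{itemize}
\end{thm}

\pf (i) A collar of $\partial X$ is symplectomorphic to an inner collar of a star-shaped hypersurface in $\C^n$. Place this hypersurface in a large ball, viewed as the complement of a hyperplane $S$ in $\CP^n$, and attach the outside part of $\CP^n$ to $X$. This gives a closed generalized complex manifold $M$ with the same type change locus. Its symplectic locus $W$ contains $S$. Let $A$ be the class of a line in $S$, so that $c_1(A)=n+1$ and $A\cdot S=1$.

We claim that $W$ is semipositive. Only $n\geq4$ needs an argument. Make a sphere in $W$ transverse to $Y$. Since $Y$ is simply connected, surgery along the circles of intersection writes its class as a sum of spherical classes in $X\cap W$ and in the attached part. The former have $c_1=0$, and the latter are multiples of $A$. So $c_1$ takes values in $(n+1)\Z$ on spheres, which proves the claim.

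Choose $J$ standard at infinity and equal to the complex structure of $\CP^n$ near $S$. Let $p,q\in S$ be distinct points, and consider a stable map of class $A$ through both. Every nonconstant component has nonnegative intersection number with $S$, and this number is positive if the component meets $S$. This includes components inside $S$, whose normal bundle is $\mathcal O(1)$. As $A\cdot S=1$, exactly one nonconstant component meets $S$. It contains $p$ and $q$ and has intersection number one. So it lies in $S$ and is the line through $p$ and $q$. This line has area $\omega(A)$, so there is no other nonconstant component, and stability excludes constant ones.

The line is regular for the constrained problem. Indeed, the restriction of $TW$ to it is $\mathcal O(2)\oplus\mathcal O(1)^{n-1}$, whose twist by $\mathcal O(-p-q)$ has vanishing $H^1$. By Remark \ref{rmk:one}, $N_A(\pt,\pt)=\pm1$. Theorem \ref{thm:vanishing} now gives $D=\emptyset$.

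(ii) Suppose that $\xi$ is overtwisted. Attach a Liouville cobordism $V$ to the standard sphere, given by (R2) if $n=2$ and by Lemma \ref{lem:cob} if $n\geq3$. Then $X\cup V$ is a generalized complex filling of $(S^{2n-1},\xi_\std)$. If $n\geq4$, its class $c_1=f^*c_1(X)$ vanishes on $\pi_2$. By (i), it has no type change. So $X$ is a semipositive strong symplectic filling of $(Y,\xi)$, which contradicts (R1). \qed

The hypothesis on $c_1$ holds whenever $H^2(X;\R)=0$. This yields statements valid in all dimensions.

\begin{cor}\label{cor:noh}
Let $n\geq2$.
\begin{itemize}
\item[\rm(i)] A generalized complex filling $X$ of $(S^{2n-1},\xi_\std)$ with $H^2(X;\R)=0$ is diffeomorphic to a ball.
\item[\rm(ii)] If a generalized complex structure on a symplectic $2n$-manifold agrees with the symplectic structure outside a compact subset of a Darboux ball, then it has no type change.
\item[\rm(iii)] There is a symplectic form near the boundary of the closed ball $B^{2n}$ which extends to a generalized almost complex structure on $B^{2n}$, but does not extend to a generalized complex structure for any twisting $3$-form.
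\end{itemize}
\end{cor}

\pf For (i), Theorem \ref{thm:filling} (i) shows that $X$ is symplectic. Its symplectic form is exact, so (R4) applies. For (ii), apply Theorem \ref{thm:filling} (i) to a closed round ball containing the compact subset in its interior.

For (iii), let $\xi$ be an overtwisted contact structure on $S^{2n-1}$ which is homotopic to $\xi_\std$ as an almost contact structure \cite{BEM}. Equip a collar of $\partial B^{2n}$ with its symplectization, with the Liouville field pointing outwards. By the choice of homotopy class, this form extends over the ball as a nondegenerate $2$-form, hence as a generalized almost complex structure. An integrable extension would contradict Theorem \ref{thm:filling} (ii). \qed

\begin{rmk}{\rm
Eliashberg and Murphy \cite{EM} construct symplectic forms on closed manifolds with one conical singularity, modelled on an overtwisted sphere. By Theorem \ref{thm:filling} (ii), such a singularity cannot be removed by inserting a generalized complex ball. Our results do not, however, obstruct generalized complex structures on any given closed manifold.

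The assumptions on $c_1$ in Sections 4 and 5 serve only to control multiple covers. They play no part in Theorem \ref{thm:main}. We expect that virtual techniques remove them, but we have not carried this out.
}\end{rmk}

\section{Symplectic spheres in generalized complex four-manifolds}

We now specialize to $n=2$, where the invariants with a single point constraint can also be controlled. Let $M$ be closed, with $W\neq\emptyset$.

\begin{lem}\label{lem:c1}
For $a$ sufficiently large, $c_1(W,\omega)$ vanishes on $W\cap\{\tau>a\}$.
\end{lem}

\pf A local frame of $K$ has the form $\rho=\rho_0+\rho_2+\rho_4$, with $\rho_2\wedge\rho_2=2\rho_0\rho_4$. On $D$ the structure is of complex type, so $\rho_2\wedge\overline\rho_2\neq0$ there. On $W$ we have $\Theta:=B+i\omega=\rho_2/\rho_0$. Hence the ratio of $4$-forms
$$\frac{\Theta\wedge\Theta}{\Theta\wedge\overline\Theta}=\frac{2\,\overline\rho_0\,\rho_4}{\rho_2\wedge\overline\rho_2}$$
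tends to zero along $D$. Since $\Theta\wedge\Theta=B^2-\omega^2+2iB\wedge\omega$ and $\Theta\wedge\overline\Theta=B^2+\omega^2$, the wedge pairing is definite on the span of $B$ and $\omega$ when $\tau$ is large.

Choose an $\omega$-compatible almost complex structure. The wedge pairing on real $(1,1)$-forms has signature $(1,3)$, and $\omega$ is a positive vector. So where $\tau$ is large, $B$ is nowhere of type $(1,1)$. Its $(2,0)$-part trivializes the canonical bundle of $(W,\omega)$ there. \qed

\begin{thm}\label{thm:four}
Let $M$ be a closed generalized complex four-manifold whose symplectic locus contains an embedded symplectic sphere $S$ with $S\cdot S\geq0$. Then the symplectic locus is all of $M$, and $(M,\omega)$ is a blow-up of $\CP^2$ or of a ruled surface.
\end{thm}

\pf By \cite{McDuff90}, it suffices to show that $D=\emptyset$. Symplectic blow-ups at points of $S$ do not affect $D$, so we may assume that $S\cdot S=0$. Then $F=[S]$ satisfies $c_1(F)=2$.

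Choose $J$ standard at infinity such that $S$ is holomorphic, and let $p\in S$. Every component of a stable map of class $F$ has nonnegative intersection number with $S$, and these numbers add up to zero. So a nonconstant component through $p$ covers $S$. Comparing areas, we see that $S$ is the only stable map of class $F$ through $p$. Its normal bundle has degree zero. By automatic transversality \cite[Section 3.3]{MS}, it is regular, and the nonzero elements of the kernel of its normal operator have no zeros. It is therefore regular for the constrained problem as well. Remark \ref{rmk:one} gives $N_F(\pt)=\pm1$.

Suppose that $D\neq\emptyset$. Take $a$ as in Lemma \ref{lem:c1}, and a generic point $q\in W$ with $\tau(q)>a+C(1+\omega(F))$. Compute the invariant at $q$ with a $0$-admissible perturbation of $I$. We obtain a holomorphic sphere $u$ of class $F$ through $q$. Applying \eqref{eq:main} with $z_0$ a minimum point of $\tau\circ u$, we find that $u$ lies in $\{\tau>a\}$. Lemma \ref{lem:c1} gives $c_1(F)=0$, a contradiction. \qed

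\begin{thebibliography}{99}

\bibitem{Bailey}
M. Bailey, Local classification of generalized complex structures, \emph{J. Differential Geom.} 95 (2013), 1--37.

\bibitem{BEM}
M. S. Borman, Y. Eliashberg and E. Murphy, Existence and classification of overtwisted contact structures in all dimensions, \emph{Acta Math.} 215 (2015), 281--361.

\bibitem{CGsurgery}
G. R. Cavalcanti and M. Gualtieri, A surgery for generalized complex structures on 4-manifolds, \emph{J. Differential Geom.} 76 (2007), 35--43.

\bibitem{CGblowup}
G. R. Cavalcanti and M. Gualtieri, Blow-up of generalized complex 4-manifolds, \emph{J. Topol.} 2 (2009), 840--864.

\bibitem{CGstable}
G. R. Cavalcanti and M. Gualtieri, Stable generalized complex structures, \emph{Proc. Lond. Math. Soc.} 116 (2018), 1075--1111.

\bibitem{CW}
G. R. Cavalcanti and B. Wensink, Symplectizing stable generalized complex four-manifolds, arXiv:2611.29572.

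\bibitem{CLS}
Z. Chen, Z. J. Liu and Y. Sheng, $\mathsf E$-Courant algebroids, \emph{Int. Math. Res. Not.} (2010), no. 22, 4334--4376.

\bibitem{Eliashberg}
Y. Eliashberg, Filling by holomorphic discs and its applications, in \emph{Geometry of low-dimensional manifolds, 2}, London Math. Soc. Lecture Note Ser. 151, Cambridge University Press, 1990, 45--67.

\bibitem{EM}
Y. Eliashberg and E. Murphy, Making cobordisms symplectic, \emph{J. Amer. Math. Soc.} 36 (2023), 1--29.

\bibitem{EFG}
N. Enrietti, A. Fino and G. Grantcharov, Tamed symplectic forms and generalized geometry, \emph{J. Geom. Phys.} 71 (2013), 103--116.

\bibitem{EH}
J. B. Etnyre and K. Honda, On symplectic cobordisms, \emph{Math. Ann.} 323 (2002), 31--39.

\bibitem{Gromov}
M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985), 307--347.

\bibitem{Gualtieri}
M. Gualtieri, Generalized complex geometry, \emph{Ann. of Math.} (2) 174 (2011), 75--123; and D.Phil. thesis, Oxford, arXiv:math/0401221.

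\bibitem{Hitchin}
N. J. Hitchin, Generalized Calabi--Yau manifolds, \emph{Q. J. Math.} 54 (2003), 281--308.

\bibitem{LSW}
H. Lang, Y. Sheng and A. Wade, $\mathsf{VB}$-Courant algebroids, $\mathsf E$-Courant algebroids and generalized geometry, \emph{Canad. Math. Bull.} 61 (2018), 588--607.

\bibitem{LWX}
Z. J. Liu, A. Weinstein and P. Xu, Manin triples for Lie bialgebroids, \emph{J. Differential Geom.} 45 (1997), 547--574.

\bibitem{McDuff90}
D. McDuff, The structure of rational and ruled symplectic 4-manifolds, \emph{J. Amer. Math. Soc.} 3 (1990), 679--712.

\bibitem{McDuff91}
D. McDuff, Symplectic manifolds with contact type boundaries, \emph{Invent. Math.} 103 (1991), 651--671.

\bibitem{MS}
D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. 52, 2012.

\bibitem{Niederkruger}
K. Niederkr\"uger, The plastikstufe -- a generalization of the overtwisted disk to higher dimensions, \emph{Algebr. Geom. Topol.} 6 (2006), 2473--2508.

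\bibitem{Polishchuk}
A. Polishchuk, Algebraic geometry of Poisson brackets, \emph{J. Math. Sci.} 84 (1997), 1413--1444.

\bibitem{Sikorav}
J.-C. Sikorav, Some properties of holomorphic curves in almost complex manifolds, in \emph{Holomorphic curves in symplectic geometry}, Progr. Math. 117, Birkh\"auser, 1994, 165--189.

\bibitem{VW}
L. Vitagliano and A. Wade, Generalized contact bundles, \emph{C. R. Math. Acad. Sci. Paris} 354 (2016), 313--317.

\end{thebibliography}
\end{document}
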